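\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Col}{\operatorname{Col}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\bD}{\mathbb D}
\newcommand{\bC}{\mathbb C}
\newcommand{\eps}{\varepsilon}

\title[Edge-coloring problems with forbidden patterns]{On the complexity of edge-coloring problems with forbidden patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a finite family $\cF$ of edge-colored graphs, an edge-coloring of a graph $G$ is called \emph{$\cF$-free} if no member of $\cF$ has a color-preserving homomorphism to $G$. Let $\Col(\cF)$ be the problem of deciding whether a given graph has such a coloring. The analogous problems for vertex-colorings are all in P or NP-complete, by work of Feder and Vardi, Kun, Bulatov, and Zhuk. For edge-colorings this is the graph case of a question raised in 2014 by Bienvenu, ten Cate, Lutz, and Wolter, and it has been answered only for special families. We prove that $\Col(\cF)$ is in P or NP-complete for every $\cF$. The result holds for all structures with unary and binary relations, so it also covers precolored and orientation problems. When the members of $\cF$ are connected, we give a decidable criterion that separates the two cases.
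\end{abstract}

\maketitle

\section{Introduction}

Let $\cF$ be a finite family of graphs whose edges are colored with colors from $[q]=\{1,\dots,q\}$. A $q$-edge-coloring of a graph $G$ is \emph{$\cF$-free} if no member of $\cF$ has a color-preserving homomorphism to $G$. We write $\Col(\cF)$ for the problem of deciding whether a given graph has an $\cF$-free coloring. The best known example comes from Ramsey theory: if $\cF$ consists of a red and a blue triangle, the problem asks whether $G$ fails to be Ramsey for $K_3$. Burr~\cite{Burr} showed that this is NP-complete, using the signal senders of Burr, Erd\H{o}s, and Lov\'asz~\cite{BEL}. Other families give problems in P, and it is natural to ask whether anything lies in between. The answer is sensitive to the definition. Kun and Ne\v{s}et\v{r}il~\cite{KN} proved that, if one colors all pairs instead of the edges, or forbids only injective homomorphisms, then problems of this kind capture all of NP up to polynomial equivalence.

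When vertices are colored instead of edges, the situation is well understood. Feder and Vardi~\cite{FV} showed that each such problem is equivalent, under randomized reductions, to a constraint satisfaction problem (CSP) on a finite domain, and Kun~\cite{Kun} removed the randomness. The theorem of Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk} then implies that the problem is in P or NP-complete. Bodirsky, Madelaine, and Mottet~\cite{BMM} later gave an algebraic proof.

Much less is known for edges. Madelaine~\cite{Madelaine} introduced the corresponding class of problems, for relations of any arity, under the name $\mathrm{MMSNP}_2$. Bienvenu, ten Cate, Lutz, and Wolter~\cite{BtCLW} showed that it coincides with guarded monotone strict NP and asked whether it has a dichotomy. Bodirsky, Kn\"auer, and Starke~\cite{BKS} placed the question within the scope of the Bodirsky--Pinsker conjecture on infinite-domain CSPs. Bodirsky and Guzm\'an-Pro~\cite{BG} proved a dichotomy for orientations avoiding a set of tournaments, and Bitter and Mottet~\cite{BiM} extended it. The work closest to ours is due to Barsukov, Mottet, and Perinti~\cite{BMP}, who used gadgets from Ramsey theory to settle certain families of colored cliques and odd cycles. To the best of our knowledge, all earlier results restrict the shape of the forbidden graphs.

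We remove this restriction, and we do so in a slightly wider setting. Fix finitely many unary and binary relation symbols. A \emph{structure} is a finite set of vertices with a relation for each symbol. An \emph{arc} is a triple $(R,u,v)$ with $(u,v)\in R$, where $u=v$ is allowed. A \emph{$q$-coloring} gives each vertex and each arc a color from $[q]$, and a \emph{pattern} is a nonempty $q$-colored structure. For a finite family $\cF$ of patterns, $\cF$-free colorings and $\Col(\cF)$ are defined as above, with a structure as input.

\begin{theorem}\label{thm:main}
For every finite family $\cF$ of patterns, $\Col(\cF)$ is in P or NP-complete.
\end{theorem}

This answers the question of~\cite{BtCLW} for relations of arity at most two. Our proof does not cover higher arities. For ordinary graphs we obtain the following.

\begin{cor}\label{cor:graphs}
Each of the following problems on graphs is in P or NP-complete.
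\begin{enumerate}[label=(\roman*)]
\item $\Col(\cF)$, for any finite family $\cF$ of edge-colored graphs.
\item The same problem when every edge comes with a list of permitted colors, and the same problem when some edges are precolored.
\item Deciding whether a graph has an orientation to which no member of a fixed finite family of oriented graphs maps homomorphically.
\end{enumerate}
\end{cor}

Theorem~\ref{thm:main} follows from a more precise statement about connected patterns. A \emph{polymorphism} of a finite relational structure is an operation on its domain that preserves all its relations when applied coordinatewise. A \emph{Siggers operation} is one that satisfies $f(x,y,z,x)=f(y,x,y,z)$.

\begin{theorem}\label{thm:criterion}
From a finite family $\cF$ of connected patterns one can compute a finite relational structure $\bD$ such that $\Col(\cF)$ is in P if $\bD$ has a Siggers polymorphism, and NP-complete otherwise.
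\end{theorem}

Our proof shares its use of sparse Ramsey gadgets and safe gluing with the work of Bishnoi, Boyadzhiyska, Clemens, Gupta, Lesgourgues, and Liebenau~\cite{BBCGLL} on minimal Ramsey graphs for cliques versus cycles. They translate a question about arbitrarily large graphs into one about a small color pattern. One direction of the translation simply restricts a coloring. The other uses senders, built from a Ramsey graph with few short cycles, which can be glued together \emph{safely}, that is, without creating a forbidden subgraph. Here $\bD$ plays the part of the color pattern, and two new difficulties appear.

First, a signal need not be able to travel. If the patterns only compare arcs that leave a common vertex, then nothing can be sent from one vertex to another. We prove that this is the worst that can happen: the signal can always be moved while at most one vertex stays fixed. Second, the usual Ramsey constructions around such a vertex are far too large for a reduction. We instead glue polynomially many copies of the input along a finite group. This enforces only most of the constraints, which is enough by the PCP theorem.

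\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} defines $\bD$ and states our main technical result, Theorem~\ref{thm:realize}. Section~\ref{sec:tractable} treats the tractable case. In Section~\ref{sec:proofs} we deduce the results above from Theorem~\ref{thm:realize}, which is then proved in Section~\ref{sec:existence}.

\section{Preliminaries}\label{sec:prelim}

Two distinct vertices are \emph{adjacent} if some arc joins them, and connectivity refers to this graph. Homomorphisms between colored structures preserve colors. Except in Section~\ref{sec:deduce}, we fix a finite family $\cF$ of connected patterns and an integer $m\ge2$ such that each pattern has at most $m$ vertices and at most $m$ arcs. A \emph{model} is a structure together with an $\cF$-free coloring.

\subsection{Types and safe gluing}

To know whether two models can be glued, we record what each of them attaches to the common part. This idea goes back to Feder and Vardi~\cite{FV} and to Cherlin, Shelah, and Shi~\cite{CSS}.

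\begin{definition}[Type]
Let $\bar a=(a_1)$ or $\bar a=(a_1,a_2)$ be a tuple of vertices of a colored structure $M$. A \emph{rooted pattern} is a connected pattern on at most $m$ vertices in which some vertices, at least one, carry the index of an entry of $\bar a$. It \emph{occurs} at $\bar a$ if it has a homomorphism to $M$ sending every vertex with index $i$ to $a_i$. The \emph{type} of $\bar a$ is the set of isomorphism classes of rooted patterns that occur at $\bar a$.
\end{definition}

There are finitely many types. The type of $\bar a$ determines the colored structure induced on $\bar a$. The type of a pair also determines the types of its two entries, which we call its \emph{ends}. Let $D_1$ be the set of types of vertices in models, and let $D_2$ be the set of types of pairs joined by an arc in models.

Replacing the vertices of a model by sets of twins gives a model and changes no types. Hence any map into a model can be made injective without changing the types of the images.

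\begin{lemma}\label{lem:glue}
Let $M_1$ and $M_2$ be models whose common vertices are the entries of a tuple $\bar a$ that has the same type in both. Then $M_1\cup M_2$ is a model, and every vertex or pair in $M_i$ has the same type in $M_1\cup M_2$ as in $M_i$.
\end{lemma}

\begin{proof}
The two models agree on $\bar a$, so their union is a colored structure. Let $Q$ be a connected pattern on at most $m$ vertices, and let $h\colon Q\to M_1\cup M_2$ be a homomorphism whose image meets $M_1$. Since $Q$ is connected, every component of $h^{-1}(M_2)$ has a vertex mapped into $\bar a$. It is therefore a rooted pattern occurring at $\bar a$ in $M_2$, and so also in $M_1$. Redefining $h$ on these components gives a homomorphism $Q\to M_1$ that agrees with $h$ on $h^{-1}(M_1)$. Both assertions follow from this and the symmetric statement for $M_2$.
\end{proof}

\subsection{The finite template}

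A \emph{face} is a connected uncolored structure $A$ whose vertices are at most $m$ positive integers. Its \emph{cells} are its one-element vertex sets and its adjacent pairs, a pair being read in increasing order. Every homomorphism from $A$ to the underlying structure of a model assigns a type to each cell. Let $R_A$ be the set of all tuples of types that arise in this way. Note that $R_A$ depends only on the isomorphism type of $A$ as an ordered structure.

Let $\bD$ be the structure on the disjoint union of $D_1$ and $D_2$ with the relations $R_A$, for all faces $A$ on subsets of $[m]$. It is computable from $\cF$. Indeed, a model can be shrunk to bounded size by keeping the image of $A$ and one occurrence of each rooted pattern in the type of each cell.

We also need a version in which cells in different positions are kept apart. For $N\ge m$, a \emph{sort} is a subset of $[N]$ of size one or two. Let $\bD_N$ have a separate domain $D_S$, a copy of $D_{|S|}$, for every sort $S$, and the relations $R_A$ for all faces on subsets of $[N]$. An $n$-ary polymorphism of $\bD_N$ is a family of maps $f_S\colon D_S^n\to D_S$ that together preserve every $R_A$. It is a Siggers polymorphism if each $f_S$ is a Siggers operation.

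\begin{definition}[Instance]
An \emph{instance} $J$ over $[N]$ consists of variables and constraints. Each variable has a sort. A variable of sort $\{i,j\}$ has two \emph{ends}, which are variables of sorts $\{i\}$ and $\{j\}$, and a variable of sort $\{i\}$ is its own end. A \emph{constraint} is a face $A$ on a subset of $[N]$ with a variable of sort $S$ on each cell $S$, such that the ends of the variable on $\{i,j\}$ are the variables on $\{i\}$ and $\{j\}$. An \emph{assignment} gives every variable of sort $S$ a value in $D_S$. It \emph{satisfies} a constraint if the resulting tuple lies in $R_A$.

We call $J$ \emph{$\Delta$-bounded} if it has a set of variables called \emph{apexes}, all of the same one-element sort, such that every other variable occurs in at most $\Delta$ constraints.
\end{definition}

Different variables may have the same ends, so an instance resembles a multigraph and is not itself an input for $\Col(\cF)$. Our main technical result turns it into one.

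\begin{theorem}\label{thm:realize}
For all $N$, $\Delta$, and $\eps>0$ there is a polynomial-time algorithm that transforms every $\Delta$-bounded instance $J$ over $[N]$ into a structure $G$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If some assignment satisfies all constraints of $J$, then $G$ has an $\cF$-free coloring.
\item If $G$ has an $\cF$-free coloring, then some assignment satisfies all but at most an $\eps$-fraction of the constraints of $J$.
\end{enumerate}
\end{theorem}

To apply it we use three known results. An operation $f$ is \emph{idempotent} if $f(x,\dots,x)=x$ for all $x$.

\begin{theorem}[\cite{Bulatov,Zhuk}]\label{thm:BZ}
If a finite structure with finitely many relations has a Siggers polymorphism, then its CSP is in P.
\end{theorem}

\begin{theorem}[\cite{Taylor,Siggers,KMM}]\label{thm:taylor}
Let $\mathcal C$ be a set of idempotent operations on a finite set that contains the projections and is closed under composition. If $\mathcal C$ contains no Siggers operation, then one can assign to every $n$-ary $f\in\mathcal C$ an index $\pi(f)\in[n]$ such that the $i$-th projection gets the index $i$ and
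\[\pi\bigl(f(g_1,\dots,g_n)\bigr)=\pi\bigl(g_{\pi(f)}\bigr).\]
\end{theorem}

\begin{theorem}[PCP theorem, in the form of~\cite{Feige}]\label{thm:pcp}
There is $\eps_0>0$ for which the following is NP-hard. Given a CNF formula in which each clause has three distinct variables and each variable occurs in five clauses, distinguish the case that it is satisfiable from the case that every truth assignment violates at least an $\eps_0$-fraction of the clauses.
\end{theorem}

\section{The tractable case}\label{sec:tractable}

\begin{lemma}\label{lem:easy}
If $\bD$ has a Siggers polymorphism, then $\Col(\cF)$ is in P.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:BZ} it suffices to reduce $\Col(\cF)$ to the CSP of $\bD$. Order the vertices of the input $G$, and introduce a variable for every vertex and every adjacent pair. For each connected induced substructure on at most $m$ vertices, impose on its cells the relation of an order-isomorphic face.

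If $G$ has an $\cF$-free coloring, then the types in this coloring form a solution. Conversely, given a solution, color each vertex and arc as prescribed by the type of its cell. Every connected induced substructure on at most $m$ vertices then has a color-preserving homomorphism to a model. The image of a pattern from $\cF$ would lie in such a substructure, so the coloring is $\cF$-free.
\end{proof}

\begin{lemma}\label{lem:sorts}
If $\bD$ has no Siggers polymorphism, then for some $N$ neither has $\bD_N$.
\end{lemma}

\begin{proof}
Suppose that $\bD_N$ has a Siggers polymorphism $(f_S)$, where $N$ is sufficiently large. By Ramsey's theorem there is an $m$-set $I\subseteq[N]$ such that, for $S\subseteq I$, the map $f_S$ depends only on $|S|$. This gives Siggers operations on $D_1$ and $D_2$. They preserve all relations of $\bD$, since every face has an order-isomorphic copy inside $I$. Send all tuples that meet both $D_1$ and $D_2$ to one fixed element. The result is a Siggers polymorphism of $\bD$.
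\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:criterion}}\label{sec:proofs}

In this section we take Theorem~\ref{thm:realize} for granted. Until Section~\ref{sec:deduce}, suppose that $\bD$ has no Siggers polymorphism, and fix $N$ as in Lemma~\ref{lem:sorts}. The sets $D_1$ and $D_2$ are nonempty. Otherwise all nonempty relations of $\bD$ would be unary, and the maximum in any linear order would be a Siggers polymorphism.

\subsection{Signals}

Choose a unary polymorphism $\rho$ of $\bD_N$ whose image is as small as possible. After passing to a power, we have $\rho\circ\rho=\rho$. Let $C_S=\rho_S(D_S)$, and let $\bC$ be the restriction of $\bD_N$ to these sets. We note three consequences.
\begin{itemize}
\item Every unary polymorphism of $\bC$ is bijective on each sort, by the choice of $\rho$. Its inverse is one of its powers, and hence also a polymorphism.
\item The ends of a type in $C_{\{i,j\}}$ lie in $C_{\{i\}}$ and $C_{\{j\}}$, because $\rho$ preserves the relations of the faces with a single arc.
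\item $\bC$ has no Siggers polymorphism, since applying $\rho$ to its arguments would give one of $\bD_N$.
\end{itemize}
The idempotent polymorphisms of $\bC$ act on $\prod_S C_S$, so Theorem~\ref{thm:taylor} provides a map $\pi$ on them.

We say that a set $\cS$ of sorts \emph{carries the signal} if any two idempotent polymorphisms of the same arity that agree on all sorts in $\cS$ have the same value of $\pi$. If $\cS$ does not carry the signal, then by identifying arguments we find binary $g,g'$ that agree on $\cS$ and have $\pi(g)=1$ and $\pi(g')=2$. In that case
\begin{equation}\label{eq:compose}
\pi\bigl(h(g,g')\bigr)=\pi(h)\qquad\text{for every binary idempotent polymorphism }h.
\end{equation}

The next lemma is where we use that relations are at most binary. The mixing of two operations in its proof is modeled on the mashups of Bodirsky and Mottet~\cite{BoM}; see also~\cite{BMM}.

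\begin{lemma}\label{lem:signal}
There are sorts $S_1,S_2$ with $|S_1\cap S_2|\le1$, each of which carries the signal on its own.
\end{lemma}

\begin{proof}
We first claim that, if $\cS\cup\cS'$ carries the signal, then so does $\cS$ or $\cS'$. Otherwise, take $g,g'$ as above for $\cS$, and $h,h'$ for $\cS'$. On $\cS$ both $h(g,g')$ and $h'(g,g')$ equal $g$, by idempotence. On $\cS'$ they agree because $h$ and $h'$ do. By~\eqref{eq:compose} they have different values of $\pi$, a contradiction.

Next we claim that, for any sort $S$ of size two, the set of all other sorts carries the signal. Otherwise there are binary $g,g'$ with $\pi(g)=1$ and $\pi(g')=2$ that differ only on $S$. A face has at most one cell of sort $S$. Hence, if we change $g$ into $g'$ one value at a time, all intermediate maps are idempotent polymorphisms. We may therefore assume that $g$ and $g'$ differ only at a single pair $(a,b)\in C_S^2$, and $a\ne b$ by idempotence. Put $c=g_S(a,b)$ and $c'=g'_S(a,b)$.

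The operations $g(y,x)$ and $g'(y,x)$ also have different values of $\pi$, and they differ only at $(b,a)$. The pair $(c,c')$ cannot equal both $(a,b)$ and $(b,a)$. So there are $h,h'$ with $\pi(h)\ne\pi(h')$ and $h_S(c,c')=h'_S(c,c')$. Now $h(g,g')$ and $h'(g,g')$ agree at $(a,b)$, and by idempotence they agree everywhere else. This contradicts~\eqref{eq:compose}.

The set of all sorts carries the signal, so by the first claim a single sort $S_1$ does. If $|S_1|=1$, take $S_2=S_1$. Otherwise the two claims together give a sort $S_2\ne S_1$ that carries the signal.
\end{proof}

For any $n$-ary polymorphism $f$ of $\bC$, let $\alpha(x)=f(x,\dots,x)$, and call $\pi(\alpha^{-1}\circ f)$ the \emph{signal} of $f$. It has the following two properties.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} Two polymorphisms that agree on $S_1$, or on $S_2$, have the same signal. Indeed, the corresponding maps $\alpha$ also agree on that sort.
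\item\label{T2} If $f$ has signal $i$ and $\sigma\colon[n]\to[n']$, then the $n'$-ary polymorphism $f(x_{\sigma(1)},\dots,x_{\sigma(n)})$ has signal $\sigma(i)$. Indeed, it has the same map $\alpha$.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:criterion}}

We encode polymorphisms by instances in the standard way (see~\cite{BBKO}). The \emph{$n$-table} has a variable $(S,\bar c)$ for every sort $S$ and every $\bar c\in C_S^n$, with ends taken coordinatewise. For each face $A$ and each choice of $n$ tuples of $R_A$ with entries in $\bC$, it has a constraint that places on every cell the $n$ entries at that cell. If an assignment satisfies the table, then composing it with $\rho$ gives an $n$-ary polymorphism of $\bC$. We call its signal the signal of the table. Every coordinate projection satisfies the table.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Clearly $\Col(\cF)$ is in NP. In view of Lemma~\ref{lem:easy}, it remains to prove NP-hardness under the assumptions of this section. Let $\Phi$ be a formula as in Theorem~\ref{thm:pcp}. We take
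\begin{itemize}
\item a $2$-table $T_z$ for each variable $z$ of $\Phi$, with coordinates indexed by the truth values;
\item a $7$-table $T_\gamma$ for each clause $\gamma$, with coordinates indexed by the seven ways to satisfy $\gamma$;
\item a $2$-table $T_{z,\gamma}$ for each variable $z$ of each clause $\gamma$, indexed like $T_z$.
\end{itemize}
Let $\sigma_{z,\gamma}$ map each way of satisfying $\gamma$ to the value it gives to $z$. For every sort $S\subseteq S_1$, identify the variable $(S,\bar c)$ of $T_{z,\gamma}$ with the variable $(S,\bar c)$ of $T_z$. For every sort $S\subseteq S_2$, identify it with the variable $(S,\bar c\circ\sigma_{z,\gamma})$ of $T_\gamma$. These identifications respect ends, so we obtain an instance $J$. The table $T_{z,\gamma}$ acts as a sender between $T_z$ and $T_\gamma$.

We check that $J$ is $\Delta$-bounded for a constant $\Delta$. If a sort is not contained in $S_1\cap S_2$, then at most six variables of that sort are identified with each other. Suppose that $S_1\cap S_2=\{p\}$, and declare the variables of sort $\{p\}$ with constant $\bar c$ to be the apexes. Any two variables of a clause take all four pairs of values among the seven ways to satisfy it. So a nonconstant tuple of $T_\gamma$ has the form $\bar c\circ\sigma_{z,\gamma}$ for at most one $z$. Hence every other variable of sort $\{p\}$ arises from at most eleven variables of the tables. As the tables have constant size, $J$ is $\Delta$-bounded.

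If $\Phi$ is satisfiable, then assigning the corresponding projection to each table satisfies $J$.

Now suppose that an assignment violates at most an $\eps$-fraction of the constraints of $J$. Each clause $\gamma$ involves seven tables, namely $T_\gamma$ and the tables $T_z$ and $T_{z,\gamma}$ for its three variables. Each table is involved in at most five clauses. So if $\eps$ is a small enough constant, fewer than an $\eps_0$-fraction of the clauses involve a table that is not satisfied. Give $z$ the signal of $T_z$ as its truth value if $T_z$ is satisfied, and any value otherwise. Consider a clause $\gamma$ whose seven tables are satisfied. By~\ref{T1} and~\ref{T2}, the signal of $T_z$ equals that of $T_{z,\gamma}$, which is the image under $\sigma_{z,\gamma}$ of the signal of $T_\gamma$. Hence $\gamma$ is satisfied.

Applying Theorem~\ref{thm:realize} to $J$ with this $\eps$ therefore reduces the problem of Theorem~\ref{thm:pcp} to $\Col(\cF)$.
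\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:graphs}}\label{sec:deduce}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choosing one component from each member of $\cF$, in all possible ways, gives families $\cF_1,\dots,\cF_k$ of connected patterns. A coloring is $\cF$-free if and only if it is $\cF_i$-free for some $i$. So the set of positive inputs of $\Col(\cF)$ is the union of the sets $Y_i$ of positive inputs of $\Col(\cF_i)$. Discard sets one at a time until none is contained in the union of the others.

If all remaining problems are in P, then so is $\Col(\cF)$. Otherwise, by Theorem~\ref{thm:criterion}, one of them, say $\Col(\cF_1)$, is NP-complete. Fix $G_0\in Y_1$ lying in no other remaining $Y_i$. Each $Y_i$ is closed under substructures and disjoint unions. Hence $G\in Y_1$ if and only if the disjoint union of $G$ and $G_0$ has an $\cF$-free coloring, and $\Col(\cF)$ is NP-complete.
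\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graphs}]
In all the patterns below, the vertices are colored in every possible way. For (i), use one binary symbol. Forbid loops, two arcs of different colors between the same two vertices, and all orientations of the members of $\cF$. A digraph is then a positive input exactly when it has no loops and its underlying graph is a positive input of the original problem. So the two problems are polynomially equivalent.

For (ii), use one symbol for each list that may occur. Forbid the same patterns with all choices of symbols, and also every arc whose color is not in its list. For (iii), let the color of an arc say whether it is kept or reversed. Forbid loops, opposite arcs with contradictory colors, and all colored digraphs that describe a forbidden oriented graph.
\end{proof}

\section{Existence of the structure $G$}\label{sec:existence}

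We now prove Theorem~\ref{thm:realize}. We start from separate copies of the constraints of $J$, and the task is to force cells that hold the same variable to receive the same type. We first construct, for a bounded set of such cells, a Ramsey system along which structures can be glued safely. We then use these systems in a bounded number of rounds, each dealing with many variables at once. The rounds are a variant of the partite construction of Ne\v{s}et\v{r}il and R\"odl~\cite{NRpartite}, from which we borrow the word \emph{picture}.

\subsection{Preliminary results}\hfill

\medskip
\noindent\textbf{Hypergraphs of large girth.}
A hypergraph has \emph{girth greater than $m$} if its incidence graph has no cycle through at most $m$ hyperedges. The following lemma is the argument of Erd\H{o}s and Hajnal~\cite{EH}, with two vertex classes.

\begin{lemma}\label{lem:EH}
Let $a_1,a_2\ge0$ be integers with $a_1+a_2\ge2$, and let $\eta>0$. For every large $n$ there is a hypergraph of girth greater than $m$ on two disjoint $n$-sets $W_1,W_2$ such that each hyperedge has $a_i$ vertices in $W_i$, and every set with at least $\eta n$ vertices in each $W_i$ contains a hyperedge.
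\end{lemma}

\begin{proof}
Choose $t=\lceil n^{1+1/(2m)}\rceil$ hyperedges independently at random. By the Chernoff bound and a union bound over at most $4^n$ sets, with high probability each of the sets in question contains $\Omega(t)$ of them. The expected number of cycles through $l\le m$ hyperedges is $O((t/n)^l)=O(\sqrt n)$. Delete one hyperedge from each such cycle.
\end{proof}

When $a_2=0$ we discard $W_2$.

\medskip
\noindent\textbf{The girth Ramsey theorem.}
We use the graph case of a theorem of Reiher and R\"odl.

\begin{theorem}[{\cite[Theorem 1.7]{RR}}]\label{thm:RR}
For every graph $B$ and all $r,m\ge1$ there are a graph $H$ and a set $\mathcal H$ of induced copies of $B$ in $H$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item In every $r$-coloring of $E(H)$, some member of $\mathcal H$ is monochromatic.
\item Any at most $m$ members of $\mathcal H$ occur in a sequence $B_1,\dots,B_k$ of members of $\mathcal H$ in which each $B_j$ meets the union of the earlier copies either in at most one vertex, or in two vertices that form an edge of both $B_j$ and an earlier copy.
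\end{enumerate}
\end{theorem}

\noindent\textbf{Groups without short relations.}
The pattern in which we glue must have no short cycles, and yet any few of its directions must generate something bounded. Groups were used to avoid short cycles in related constructions by Otto~\cite{Otto}. To keep the size polynomial we use perfect hashing, as in~\cite{AYZ}.

\begin{lemma}\label{lem:group}
For every $k\ge2$ there is an increasing function $\beta$ such that, given $n$, one can construct in time polynomial in $n$ a finite group $\Omega$ and elements $g_1,\dots,g_n$ of order $k$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $g_{i_1}^{e_1}\cdots g_{i_l}^{e_l}\ne1$ whenever $1\le l\le m$, consecutive indices differ, and $0<e_j<k$ for all $j$.
\item Any $t$ of the $g_i$ generate a subgroup of order at most $\beta(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A free product of finitely many finite groups is residually finite~\cite{Gruenberg}. Hence there is a finite group $Z$ with elements $z_1,\dots,z_{m^2}$ of order $k$ that satisfy (i).

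A random map $[n]\to[m^2]$ is injective on a given set of size at most $m$ with probability at least $1/2$. By the method of conditional expectations, we can find in polynomial time a map that is injective on at least half of the sets in any given collection of such sets. Repeating this gives $L=O(\log n)$ maps $h_1,\dots,h_L$ such that every set of size at most $m$ is mapped injectively by one of them.

Let $\Omega=Z^L$ and $g_i=(z_{h_1(i)},\dots,z_{h_L(i)})$. Then $|\Omega|$ is polynomial in $n$. For (i), look at a coordinate $j$ for which $h_j$ is injective on $\{i_1,\dots,i_l\}$. For (ii), note that the $L$ coordinates show at most $m^{2t}$ different $t$-tuples on $t$ given generators. So the subgroup embeds into $Z^{m^{2t}}$.
\end{proof}

\subsection{Construction of safe families}

Fix an instance $J$. We ignore variables that occur in no constraint.

A \emph{picture} $\Pi$ has finitely many vertices, each labeled by a variable of $J$ with a one-element sort, and a set of edges. An \emph{edge} with label $x$ is a triple $(x,u,v)$, where $x$ is a variable of sort $\{i,j\}$ with $i<j$, and the \emph{tail} $u$ and \emph{head} $v$ are labeled by the ends of $x$ of sorts $\{i\}$ and $\{j\}$. Edges with different labels may be parallel. The vertices and edges are the \emph{cells} of $\Pi$. A \emph{map} of pictures preserves labels and edges. Each constraint of $J$ is a picture in the obvious way.

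A picture $\Pi$ defines a structure $G(\Pi)$ on the same vertices. On each cell with label $x$ we place all unary relations and arcs that some constraint of $J$ has on a cell with variable $x$. Here loops count as belonging to vertices.

For the next definition, let $s$ be an assignment that satisfies all of $J$. None of our constructions will depend on $s$.

\begin{definition}[Sound picture]
A \emph{realization} of a picture is a map from its vertices to a model under which every cell with label $x$ has type $s(x)$. A picture is \emph{small} if it is connected and has at most $m$ edges. A picture is \emph{sound} if each of its small subpictures has a realization.
\end{definition}

Every constraint is sound, because $s$ satisfies it.

\begin{lemma}\label{lem:sound}
If $\Pi$ is sound, then $G(\Pi)$ has an $\cF$-free coloring. Moreover:
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} A picture that has a map to a sound picture is sound.
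\item\label{S2} The union of two sound pictures is sound if they are disjoint, or if their common vertices are exactly the vertices of one common cell.
\item\label{S3} A picture is sound if all its small subpictures are sound.
\end{enumerate}
\end{lemma}

\begin{proof}
Everything that $G(\Pi)$ has on a cell with label $x$ is recorded, with a color, in the type $s(x)$. Use these colors. There is no conflict, since two parallel edges form a small picture and thus have equal types. The image of a pattern from $\cF$ would be covered by a small subpicture, and a realization would then map the pattern to a model. So the coloring is $\cF$-free.

Properties~\ref{S1} and~\ref{S3} and the disjoint case of~\ref{S2} are immediate. Let $Q$ be a small subpicture of $\Pi_1\cup\Pi_2$ that lies in neither $\Pi_i$. Split its edges into nonempty sets $E_1\subseteq\Pi_1$ and $E_2\subseteq\Pi_2$. Each $E_i$ together with the common cell forms a small picture, so it has a realization, which we may take to be injective. The common cell has the same type in the two models. Gluing them along it gives a realization of $Q$, by Lemma~\ref{lem:glue}.
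\end{proof}

For a variable $x$, an \emph{$x$-unit} is a picture consisting of some cells with label $x$ and their vertices. It maps to a single cell of a constraint, so it is sound. The following notion takes the place of the safe colorings in~\cite{BBCGLL}.

\begin{definition}[Safe family]
Let $X$ be an $x$-unit, and let $(\lambda_i)_{i\in I}$ be a finite family of injective maps from $X$ to some picture. Given disjoint pictures $\Pi_i$, each with a specified copy of $X$ called its \emph{port}, we \emph{glue along the family} by identifying the copy of $u$ in $\Pi_i$ with the copy of $v$ in $\Pi_j$ whenever $\lambda_i(u)=\lambda_j(v)$. The family is \emph{safe} if the result is sound whenever all $\Pi_i$ are.
\end{definition}

Subfamilies of a safe family are safe, as we may take $\Pi_i=X$ for the omitted indices. By~\ref{S2}, identifying one vertex from each picture, all with the same label, is gluing along a safe family.

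\begin{lemma}\label{lem:girth}
Consider disjoint sound pictures, each with some pairwise vertex-disjoint ports. Suppose that some of the ports are grouped into disjoint \emph{blocks}, each with at most one port from any picture, and that each block is glued along a safe family. If the incidence graph of pictures and blocks has no cycle through at most $m$ pictures, then the result is sound.
\end{lemma}

\begin{proof}
Ports within a picture are disjoint, so each vertex takes part in the identifications of at most one block. A small subpicture of the result is covered by at most $m$ of the pictures. By~\ref{S3} we may thus delete all other pictures and assume that the incidence graph is a forest.

We use induction on the number of blocks. If there is none, then~\ref{S2} applies. Otherwise remove one block. Each component of the remaining forest gives a sound picture by induction, and it contains at most one port of the removed block. Gluing these ports preserves soundness because the family is safe.
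\end{proof}

\begin{lemma}\label{lem:ramsey}
For every $x$-unit $X$ and every $r$ there is a safe family $(\lambda_i)_{i\in I}$ with $|I|\ge2$ such that, for every $r$-coloring of the cells of the target picture, the $x$-cells of some $\lambda_i(X)$ all have the same color. The family depends only on $r$ and on the underlying directed graph of $X$.
\end{lemma}

\begin{proof}
If $X$ has only one $x$-cell, take two disjoint copies. Assume that it has more, and that $r\ge2$, so that $|I|\ge2$ is automatic.

Suppose first that the $x$-cells are vertices. Apply Lemma~\ref{lem:EH} with $a_1=|V(X)|$, $a_2=0$, and $\eta=1/r$, and map $X$ onto each hyperedge. The largest color class contains a hyperedge. The family is safe by Lemma~\ref{lem:girth}, with single vertices as ports.

Now suppose that the $x$-cells are edges. Theorem~\ref{thm:RR} does not distinguish tails from heads, so we first arrange an ordering property in the style of~\cite{NRorder}. Apply Lemma~\ref{lem:EH} with $\eta=1/2$ and place a copy of $X$ on each hyperedge, with tails in $W_1$ and heads in $W_2$. Call these copies \emph{basic}, and let $B$ be their union. As before, they form a safe family. In any linear order of $W_1\cup W_2$, half of one class precedes half of the other. Hence, in any linear order of $V(B)$, some basic copy has all its tails before all its heads, or all its heads before all its tails.

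Apply Theorem~\ref{thm:RR} to the underlying graph of $B$ with $r^2$ colors, obtaining $H$ and $\mathcal H$. Let $\widetilde H$ be the $x$-unit with a tail $v^-$ and a head $v^+$ for each $v\in V(H)$, and with edges $v^-w^+$ and $w^-v^+$ for each $vw\in E(H)$. Fix an isomorphism from $B$ to each $B'\in\mathcal H$. Then $B'$ lifts to two vertex-disjoint subpictures of $\widetilde H$: the \emph{forward} lift, in which the tails of $B$ are tails, and the \emph{backward} lift. Our family consists of the basic copies in all forward lifts.

Given an $r$-coloring of $\widetilde H$, order $V(H)$ and color each edge $vw$ with $v<w$ by the pair of colors of $v^-w^+$ and $w^-v^+$. Some $B'\in\mathcal H$ is monochromatic. It contains a basic copy whose tails all precede, or all follow, its heads. The forward lift of that copy is monochromatic.

It remains to show that the family is safe. Gluing first the pictures that belong to the same $B'$ gives sound pictures $\Pi_{B'}$, each containing the forward lift of $B'$. A small subpicture of the final result is covered by at most $m$ of these. Take a sequence $B_1,\dots,B_k$ as in Theorem~\ref{thm:RR} that includes the corresponding copies. For $j=1,\dots,k$ in turn, add $\Pi_{B_j}$ and then the backward lift of $B_j$, which is an $x$-unit and hence sound. Before step $j$, both lifts of every vertex and edge of $B_1\cup\dots\cup B_{j-1}$ are present. So each picture we add meets the current union in nothing, in one vertex, or in the two vertices of a common edge. By~\ref{S2} the union is sound, and~\ref{S3} completes the proof.
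\end{proof}

\subsection{Construction of $G$}

Let $J$ be $\Delta$-bounded. From now on, a \emph{constant} may depend on $\cF$, $N$, $\Delta$, and $\eps$, but not on $J$.

Let $\cX_0$ be the set of variables of two-element sort that have an apex as an end. A variable that is not an apex is an end of at most $\Delta m$ variables. We can therefore greedily split the non-apex variables outside $\cX_0$ into $\kappa=2\Delta m$ classes $\cX_1,\dots,\cX_\kappa$, so that no two variables in a class have a common end. Put
\[r=|D_1|+|D_2|\qquad\text{and}\qquad \eta=\frac{\eps}{(\kappa+1)m^2\Delta}.\]

A \emph{typing} of a picture assigns to each vertex a type in $D_1$ and to each edge a type in $D_2$. It is \emph{consistent} if every map from a constraint of $J$ into the picture yields a tuple that satisfies this constraint. A consistent typing pulls back, along any map, to a consistent typing.

A \emph{tie} is a nonempty set of cells with the same label. A typing \emph{breaks} a tie if it is not constant on it. We work with pictures $\Pi$ equipped with an indexed family $\cT$ of ties. For a set $V$ of non-apex variables with one-element sorts, let $\Gamma_V$ be the graph on the vertices of $\Pi$ with labels in $V$ in which two vertices are adjacent if they lie in cells of a common tie. For an increasing function $b$, we call $(\Pi,\cT)$ \emph{$b$-local} if every component of every $\Gamma_V$ has at most $b(|V|)$ vertices.

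Let $\Pi_0$ be the disjoint union of the constraints of $J$, with all vertices labeled by the same apex identified. Each constraint contains at most one apex, so $\Pi_0$ is sound by~\ref{S2}. For each non-apex variable, let $\cT_0$ contain the tie of all cells with that label. Then $(\Pi_0,\cT_0)$ is $b_0$-local for $b_0(t)=\Delta t$.

\begin{lemma}\label{lem:round}
For $j=0,\dots,\kappa$ in turn, one can construct from $(\Pi_j,\cT_j)$ in polynomial time a pair $(\Pi_{j+1},\cT_{j+1})$ and a nonempty set $\Omega_j$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\Pi_{j+1}$ is sound for every assignment that satisfies $J$.
\item For each tie in $\cT_j$ whose label is not in $\cX_j$, the family $\cT_{j+1}$ has $|\Omega_j|$ ties with that label. It has no other ties.
\item $(\Pi_{j+1},\cT_{j+1})$ is $b_{j+1}$-local for a function $b_{j+1}$ that does not depend on $J$.
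\item If a consistent typing of $\Pi_{j+1}$ breaks $t$ ties, then some consistent typing of $\Pi_j$ breaks at most $t/|\Omega_j|+\eta|\cT_j|$ ties.
\end{enumerate}
\end{lemma}

\begin{proof}
We first treat $j\ge1$, and explain the changes for $j=0$ at the end.

\smallskip
\noindent\emph{The construction.}
Consider the ties with labels in $\cX_j$, and repeatedly merge those that share a vertex. Different variables in $\cX_j$ have no common end, so only ties with the same label are merged. We obtain pairwise vertex-disjoint units. The vertex set of an $x$-unit among them is connected in $\Gamma_V$, where $V$ is the set of ends of $x$, so it has at most $b_j(2)$ elements. Thus only a constant number of directed graphs occur as units.

For each unit $U$, take a family from Lemma~\ref{lem:ramsey}, say with $L_U$ members. Lemma~\ref{lem:EH} gives an $L_U$-uniform hypergraph $\mathcal E_U$ of girth greater than $m$ on $k$ vertices in which every set of at least $\eta k$ vertices contains a hyperedge. We can use the same constant $k$ for all units. Take a group $\Omega_j=\Omega$ from Lemma~\ref{lem:group} with one element $g_U$ of order $k$ for each unit. Place a copy of $\mathcal E_U$ on every coset $\omega\langle g_U\rangle$, and call the hyperedges of these copies the \emph{$U$-blocks}.

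For each $\omega\in\Omega$ we form a blow-up $\Pi^\omega$ of $\Pi_j$. For every unit $U$, replace each vertex of $U$ by one twin for each $U$-block containing $\omega$. If there is no such block, keep the vertex. Every edge of $\Pi_j$ is replaced by all edges with the same label between twins of its two vertices. For each $U$-block containing $\omega$, the corresponding twins form a copy of $U$, which we take as a port. The number of twins of a vertex is at most a constant $d$.

We obtain $\Pi_{j+1}$ from the disjoint union of all $\Pi^\omega$ by gluing the $L_U$ ports of each $U$-block along the family chosen for $U$. For every $\omega$ and every tie $Y\in\cT_j$ whose label is not in $\cX_j$, we put into $\cT_{j+1}$ the set of all cells that come from $\Pi^\omega$ and lie over $Y$. This gives (b). All Ramsey systems, hypergraphs, and the group $Z$ of Lemma~\ref{lem:group} come from a fixed finite list, so the construction takes polynomial time.

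\smallskip
\noindent\emph{Proof of (a).}
Each $\Pi^\omega$ maps to $\Pi_j$ and so is sound. By Lemma~\ref{lem:girth} it suffices to exclude a cycle through at most $m$ elements of $\Omega$ in the incidence graph of $\Omega$ and the blocks. If all blocks of such a cycle belong to one unit $U$, then the cycle lies in one copy of $\mathcal E_U$, which is impossible. Otherwise, split the cycle into maximal runs of blocks belonging to the same unit. A run of $U$-blocks joins two different elements of a coset of $\langle g_U\rangle$. Going around the cycle thus gives a relation that contradicts Lemma~\ref{lem:group}(i).

\smallskip
\noindent\emph{Proof of (c).}
Given $V$, let $V'\supseteq V$ consist of all non-apex ends of variables with an end in $V$. Then $|V'|\le2\Delta m|V|$. Say that $(\omega,v)$ \emph{represents} a vertex of $\Pi_{j+1}$ if that vertex comes from a twin of $v$ in $\Pi^\omega$. Fix such a pair with the label of $v$ in $V$. Let $Q$ be the component of $v$ in the graph $\Gamma_{V'}$ of $\Pi_j$, and let $\Omega_Q$ be generated by the $g_U$ for which $U$ meets $Q$. As the units are disjoint, $|\Omega_Q|\le\beta(|Q|)$.

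Consider the vertices with labels in $V$ that have a representative in $\omega\Omega_Q\times Q$. Then all their representatives lie in this set. Indeed, two representatives $(\omega_1,v_1)$ and $(\omega_2,v_2)$ of one vertex are either equal, or $v_1,v_2$ lie in one unit $U$ and $\omega_2\in\omega_1\langle g_U\rangle$. In the second case the label of $U$ has an end in $V$, so the vertex set of $U$ is connected in $\Gamma_{V'}$. Moreover, every new tie comes from a single $\Pi^{\omega'}$ and lies over an old tie. It follows that the vertices under consideration form a union of components of the new graph $\Gamma_V$. There are at most $d|Q|\beta(|Q|)$ of them, and $|Q|\le b_j(2\Delta m|V|)$. This defines $b_{j+1}$.

\smallskip
\noindent\emph{Proof of (d).}
Let $\psi$ be a consistent typing of $\Pi_{j+1}$ that breaks $t$ ties. Call $\omega$ \emph{good for the $x$-unit $U$} if $\psi$ is constant on the $x$-cells of some port of $U$ in $\Pi^\omega$. By Lemma~\ref{lem:ramsey}, every $U$-block contains an element that is good for $U$. By the choice of $\mathcal E_U$, fewer than $\eta|\Omega|$ elements fail to be good for $U$.

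For each $\omega$, map $\Pi_j$ into $\Pi^\omega$ by selecting one copy of every unit, choosing a port on which $\psi$ is constant whenever there is one. Pulling back $\psi$ gives a consistent typing $\psi_\omega$ of $\Pi_j$. A tie with label in $\cX_j$ is broken by $\psi_\omega$ only if $\omega$ is not good for its unit. Any other tie $Y$ is broken by $\psi_\omega$ only if $\psi$ breaks the new tie indexed by $\omega$ and $Y$. Averaging over $\omega$ gives (d).

\smallskip
\noindent\emph{The round $j=0$.}
Here the apexes are not copied. Delete them from $\Pi_0$, and let each vertex that loses an edge keep the label of that edge as a \emph{mark}. No vertex gets two marks, since the constraints meet only in apexes and each contains at most one. The ties with labels in $\cX_0$ become pairwise disjoint sets of at most $\Delta$ vertices, and these are our units.

We run the construction above, using the vertex case of Lemma~\ref{lem:ramsey}, with twins inheriting marks. Afterwards we \emph{restore} the picture: we add a single vertex for each apex, and join each marked vertex to the appropriate apex by an edge labeled with its mark. The proofs of (b), (c), and (d) are unchanged, where in (d) the color of a marked vertex is the type of its restored edge.

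For (a), note that in $\Pi_0$ without its apexes, the marks within any one component all refer to the same apex. This property survives taking twins and identifying vertices with equal marks. Call a marked picture with this property sound if its restoration is sound, and require maps to preserve marks. We check the properties of Lemma~\ref{lem:sound} for this notion.

Property~\ref{S1} is clear. A restoration arises from the restorations of the components, each containing at most one apex, by identifying single vertices. So a marked picture is sound if and only if its components are. This gives~\ref{S2} for disjoint unions. It also gives~\ref{S3}, since a small subpicture of a restoration lies in the restoration of a marked subpicture whose components are small. Finally, gluing two components at a marked vertex amounts to gluing their restorations along an edge, so~\ref{S2} holds at marked vertices. Lemma~\ref{lem:girth}, the vertex case of Lemma~\ref{lem:ramsey}, and the proof of (a) use nothing more.
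\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
Let $G=G(\Pi_{\kappa+1})$. The number of rounds is constant, so $G$ is constructed in polynomial time. Part (i) follows from Lemma~\ref{lem:round}(a) and Lemma~\ref{lem:sound}.

For (ii), suppose that $G$ has an $\cF$-free coloring. A map from a constraint into $\Pi_{\kappa+1}$ is a homomorphism from its face to $G$. Hence the types in the coloring form a consistent typing of $\Pi_{\kappa+1}$. It breaks no ties, because by (b) none are left.

Put $w_j=|\cT_0|\,|\Omega_0|\cdots|\Omega_{j-1}|$, so that $|\cT_j|\le w_j$. By (d) and downward induction on $j$, some consistent typing of $\Pi_j$ breaks at most $(\kappa+1-j)\eta w_j$ ties. In particular, some consistent typing of $\Pi_0$ breaks at most $(\kappa+1)\eta|\cT_0|$ ties.

Give each variable of $J$ the type of one of its cells in this typing. Each apex labels only one vertex, so every constraint that contains no variable with a broken tie is satisfied. A broken tie affects at most $\Delta$ constraints, and $|\cT_0|$ is at most $m^2$ times the number of constraints. By the choice of $\eta$, at most an $\eps$-fraction of the constraints is violated.
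\end{proof}

\section{Concluding remarks}

We have shown that, for relations of arity at most two, a coloring problem with connected forbidden patterns is tractable or NP-complete together with the CSP of its finite structure of types. The definition of $\bD$ and the proof of Lemma~\ref{lem:easy} make sense in any arity. The obstacle lies in the hardness proof. With larger arities, a signal may be confined to tuples that contain two or more fixed vertices, while Theorem~\ref{thm:realize} allows only one apex in each constraint. This leaves the remaining part of the question in~\cite{BtCLW}.

\begin{problem}
Extend Theorem~\ref{thm:main} to relations of arity three and more.
\end{problem}

Our reduction uses the PCP theorem and a group whose size grows with the input, so it is not a replacement of constraints by fixed gadgets. For this reason it does not establish the algebraic hardness condition in the Bodirsky--Pinsker conjecture, although it gives the predicted dichotomy.

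\begin{problem}
Suppose that $\bD$ has no Siggers polymorphism. Is there always a reduction from satisfiability to $\Col(\cF)$ that replaces variables and clauses by fixed gadgets?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AYZ} N.~Alon, R.~Yuster, and U.~Zwick, \emph{Color-coding}, J. ACM \textbf{42} (1995).

\bibitem{BMP} A.~Barsukov, A.~Mottet, and D.~Perinti, \emph{Edge-colouring problems with forbidden patterns and planted colours}, arXiv preprint, 2025.

\bibitem{BBKO} L.~Barto, J.~Bul\'in, A.~Krokhin, and J.~Opr\v{s}al, \emph{Algebraic approach to promise constraint satisfaction}, J. ACM \textbf{68} (2021).

\bibitem{BtCLW} M.~Bienvenu, B.~ten Cate, C.~Lutz, and F.~Wolter, \emph{Ontology-based data access: a study through disjunctive Datalog, CSP, and MMSNP}, ACM Trans. Database Syst. \textbf{39} (2014).

\bibitem{BBCGLL} A.~Bishnoi, S.~Boyadzhiyska, D.~Clemens, P.~Gupta, T.~Lesgourgues, and A.~Liebenau, \emph{On the minimum degree of minimal Ramsey graphs for cliques versus cycles}, SIAM J. Discrete Math. \textbf{37} (2023).

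\bibitem{BiM} Z.~Bitter and A.~Mottet, \emph{Generalized completion problems with forbidden tournaments}, Proc. MFCS, 2024.

\bibitem{BG} M.~Bodirsky and S.~Guzm\'an-Pro, \emph{Forbidden tournaments and the orientation completion problem}, SIAM J. Discrete Math. \textbf{39} (2025).

\bibitem{BKS} M.~Bodirsky, S.~Kn\"auer, and F.~Starke, \emph{ASNP: a tame fragment of existential second-order logic}, Proc. CiE, 2020.

\bibitem{BMM} M.~Bodirsky, F.~Madelaine, and A.~Mottet, \emph{A proof of the algebraic tractability conjecture for monotone monadic SNP}, SIAM J. Comput. \textbf{50} (2021).

\bibitem{BoM} M.~Bodirsky and A.~Mottet, \emph{A dichotomy for first-order reducts of unary structures}, Log. Methods Comput. Sci. \textbf{14} (2018).

\bibitem{Bulatov} A.~A. Bulatov, \emph{A dichotomy theorem for nonuniform CSPs}, Proc. FOCS, 2017.

\bibitem{Burr} S.~A. Burr, \emph{On the computational complexity of Ramsey-type problems}, Mathematics of Ramsey Theory, Springer, 1990.

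\bibitem{BEL} S.~A. Burr, P.~Erd\H{o}s, and L.~Lov\'asz, \emph{On graphs of Ramsey type}, Ars Combin. \textbf{1} (1976).

\bibitem{CSS} G.~Cherlin, S.~Shelah, and N.~Shi, \emph{Universal graphs with forbidden subgraphs and algebraic closure}, Adv. Appl. Math. \textbf{22} (1999).

\bibitem{EH} P.~Erd\H{o}s and A.~Hajnal, \emph{On chromatic number of graphs and set-systems}, Acta Math. Acad. Sci. Hungar. \textbf{17} (1966).

\bibitem{FV} T.~Feder and M.~Y. Vardi, \emph{The computational structure of monotone monadic SNP and constraint satisfaction: a study through Datalog and group theory}, SIAM J. Comput. \textbf{28} (1998).

\bibitem{Feige} U.~Feige, \emph{A threshold of $\ln n$ for approximating set cover}, J. ACM \textbf{45} (1998).

\bibitem{Gruenberg} K.~W. Gruenberg, \emph{Residual properties of infinite soluble groups}, Proc. London Math. Soc. (3) \textbf{7} (1957).

\bibitem{KMM} K.~Kearnes, P.~Markovi\'c, and R.~McKenzie, \emph{Optimal strong Mal'cev conditions for omitting type 1 in locally finite varieties}, Algebra Universalis \textbf{72} (2014).

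\bibitem{Kun} G.~Kun, \emph{Constraints, MMSNP and expander relational structures}, Combinatorica \textbf{33} (2013).

\bibitem{KN} G.~Kun and J.~Ne\v{s}et\v{r}il, \emph{Forbidden lifts (NP and CSP for combinatorialists)}, European J. Combin. \textbf{29} (2008).

\bibitem{Madelaine} F.~Madelaine, \emph{Universal structures and the logic of forbidden patterns}, Log. Methods Comput. Sci. \textbf{5} (2009).

\bibitem{NRorder} J.~Ne\v{s}et\v{r}il and V.~R\"odl, \emph{On a probabilistic graph-theoretical method}, Proc. Amer. Math. Soc. \textbf{72} (1978).

\bibitem{NRpartite} J.~Ne\v{s}et\v{r}il and V.~R\"odl, \emph{Simple proof of the existence of restricted Ramsey graphs by means of a partite construction}, Combinatorica \textbf{1} (1981).

\bibitem{Otto} M.~Otto, \emph{Highly acyclic groups, hypergraph covers, and the guarded fragment}, J. ACM \textbf{59} (2012).

\bibitem{RR} C.~Reiher and V.~R\"odl, \emph{The girth Ramsey theorem}, arXiv:2308.15589.

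\bibitem{Siggers} M.~H. Siggers, \emph{A strong Mal'cev condition for locally finite varieties omitting the unary type}, Algebra Universalis \textbf{64} (2010).

\bibitem{Taylor} W.~Taylor, \emph{Varieties obeying homotopy laws}, Canad. J. Math. \textbf{29} (1977).

\bibitem{Zhuk} D.~Zhuk, \emph{A proof of the CSP dichotomy conjecture}, J. ACM \textbf{67} (2020).

\end{thebibliography}

\end{document}
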